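\documentclass[11pt,reqno]{amsart}
\title[Finitary codings of 3-colorings and domino tilings]{Finitary codings of proper 3-colorings, the six-vertex model and domino tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amsthm, amssymb, microtype, geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ze}{\Z^2_{\mathrm{even}}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\iid}{i.i.d.}
\renewcommand{\Pr}{\mathbb{P}}
\DeclareMathOperator{\cyc}{cyc}

\begin{document}

\begin{abstract}
We show that the uniform proper 3-coloring and the uniform domino tiling of $\Z^2$ are finitary factors of an \iid\ process, as is the zero-slope six-vertex model with weights $a=b=1$ and $1\le c\le 2$. One fair bit per vertex suffices. The monotone representations of these models single out a sublattice, and so lead to codings which commute with only some of the translations. The main step is to remove the sublattice, using a regenerative structure in a pair of independent samples. This gives finitary counterparts of the Bernoulli theorems of Ray--Spinka~\cite{RS3} and Burton--Pemantle~\cite{BP}.
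\end{abstract}

\maketitle

\section{Introduction and main results}

A basic question about a stationary random field is whether it is a \textbf{factor} of an \iid\ process, that is, whether it can be computed from independent random variables by a rule which commutes with translations. A factor is \textbf{finitary} if the output at a vertex can almost surely be read off from a finite window of the input. This is a real restriction. The low-temperature plus state of the Ising model is a factor of an \iid\ process, but van den Berg and Steif~\cite{BS} showed that it is not a finitary one.

Among the best-known random fields with hard constraints are the measures of maximal entropy for proper 3-colorings and for domino tilings of $\Z^2$. Each is unique, and we call them the \textbf{uniform 3-coloring} and the \textbf{uniform domino tiling}. Burton and Pemantle~\cite{BP} proved that the latter is Bernoulli. The result for colorings is much more recent.

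\begin{thm}[Ray--Spinka~\cite{RS3}]\label{thm:RS}
The uniform 3-coloring of $\Z^2$ is a factor of an \iid\ process.
\end{thm}

To our knowledge, it has remained open whether either field is a finitary factor. The general criteria for Markov random fields~\cite{BS,HS,SpMix} require the influence of every boundary condition to fade with distance, whereas in these two models a boundary condition can freeze a whole box. One may instead turn to a monotone representation. For tilings, this is the uniform spanning tree.

\begin{thm}[Tim\'ar~\cite{Timar}]\label{thm:Timar}
The uniform spanning tree of $\Z^2$ is a finitary factor of an \iid\ process.
\end{thm}

Temperley's bijection turns a spanning tree of $2\Z^2$ into a domino tiling of $\Z^2$, so the resulting coding of tilings commutes only with $2\Z^2$. The monotone representation of 3-colorings has the same defect, since it treats even and odd vertices differently. The sublattice cannot be chosen by the coding itself, because every factor of an \iid\ process is mixing.

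Our way around this comes from Spinka's work~\cite{SpRen} on renewal point processes. The alternating Poisson process considered there also carries a global two-fold choice, which no factor of its uncolored points can make. The idea in~\cite{SpRen} is to find a regenerative factor, given which the process falls into independent finite pieces, and to regard these pieces as marks which may be discarded and drawn again. We apply this idea to a \emph{pair} of samples. If one sample is coded using the even sublattice and the other using the odd sublattice, then an odd translation merely exchanges the two. We look for a regenerative factor of the pair which does not know which sample is which, and then draw that information again, separately on each piece.

\begin{thm}\label{thm:colorings}
The uniform 3-coloring of $\Z^2$ is a finitary factor of an \iid\ process.
\end{thm}

The proof applies to a one-parameter family of measures. A \textbf{plaquette} is the set of four corners of a unit square of $\Z^2$. For $c\ge1$ and a box $Q\subset\Z^2$, consider the proper colorings with colors $\{0,1,2\}$ which, outside $Q$, equal $0$ on even vertices and $1$ on odd vertices. Let $\sP_Q$ give each of them probability proportional to $c^{N}$, where $N$ is the number of plaquettes which meet $Q$ and carry only two colors. This is the six-vertex model with weights $(1,1,c)$, written in terms of colorings.

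\begin{thm}\label{thm:six}
Let $1\le c\le2$. As $Q\uparrow\Z^2$, the measures $\sP_Q$ converge to a stationary measure $\mu_c$, and $\mu_c$ is a finitary factor of an \iid\ process.
\end{thm}

The measure $\mu_1$ is the uniform 3-coloring~\cite{RS3}, so Theorem~\ref{thm:colorings} is a special case of Theorem~\ref{thm:six}. The point of the theorem is the coding; for the limit, see also~\cite{GL}. The same method handles tilings.

\begin{thm}\label{thm:domino}
The uniform domino tiling of $\Z^2$ is a finitary factor of an \iid\ process.
\end{thm}

We now state the general result behind these theorems. Let $X$ be a stationary process on $\Z^2$ with a finite alphabet, let $X'$ be an independent copy of it, and let $W$ be an \iid\ process independent of both. We call $X$ \textbf{pair-regenerative} if there is a partition $\cC$ of $\{v:X_v\ne X'_v\}$ into finite sets, called \textbf{clusters}, which is a finitary factor of $(X,X',W)$ and has the following properties.
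\begin{enumerate}
\item[(R1)] The partition does not change when the inputs $X$ and $X'$ are interchanged.
\item[(R2)] For every finite $C\subset\Z^2$, the law of $(X,X',\cC)$, restricted to the event $C\in\cC$, is invariant under exchanging the values of $X$ and $X'$ on $C$.
\end{enumerate}

\begin{thm}\label{thm:root}
Let $X$ be a stationary pair-regenerative process, and let $\Gamma$ be a subgroup of $\Z^2$ whose index is a power of two. If $X$ is a finitary $\Gamma$-factor of an \iid\ process, then it is a finitary factor of an \iid\ process.
\end{thm}

Section~\ref{sec:app} lists some consequences, and Section~\ref{sec:prelim} contains definitions and the results that we quote. Theorems~\ref{thm:root} and~\ref{thm:domino} are proved in Section~\ref{sec:pairs}. The proof of Theorem~\ref{thm:six} has two parts. Section~\ref{sec:even} constructs a coding which commutes with even translations, and Section~\ref{sec:disagree} shows that $\mu_c$ is pair-regenerative. They are combined in Section~\ref{sec:proof}.

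\section{Applications}\label{sec:app}

Given a proper 3-coloring, orient each dual edge so that the color increases by $1$ modulo $3$ when one crosses it from right to left. Every dual vertex then has two incoming arrows, and the two-colored plaquettes correspond to the vertices of weight $c$ in the six-vertex model. The arrows are a local function of the colors, so Theorem~\ref{thm:six} gives the following.

\begin{cor}\label{cor:arrows}
The zero-slope six-vertex model with $a=b=1$ and $1\le c\le2$ is a finitary factor of an \iid\ process. In particular, so is square ice.
\end{cor}

Ray and Spinka~\cite{RSgrad} earlier obtained finitary codings for gradients of this model at large $c$, equivariant under even translations only. For $c>2$ this restriction is unavoidable. There the zero-slope states are antiferroelectric: two of them are exchanged by odd translations~\cite{GP}, and their average is not mixing. Thus $c=2$ is the right endpoint in Corollary~\ref{cor:arrows}.

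Our codings use continuous random variables, but far less randomness is needed.

\begin{cor}
Let $X$ have law $\mu_c$ with $1\le c\le2$, or be the uniform domino tiling. Then $X$ is a finitary factor of every finite-valued \iid\ process whose entropy exceeds that of $X$. In particular, it is a finitary factor of independent fair bits, one at each vertex.
\end{cor}

\begin{proof}
Meyerovitch and Spinka~\cite[Theorem~1.1]{MS} proved that a finite-valued finitary factor $X$ of an \iid\ process is also a finitary factor of finite-valued \iid\ processes with entropy arbitrarily close to that of $X$. Keane and Smorodinsky~\cite{KS} proved that a finite-valued \iid\ sequence is a finitary factor of any other with larger entropy, and this can be applied in each row. Finally, the topological entropies of 3-colorings and of domino tilings are $0.4315\ldots$ and $0.2915\ldots$ \cite{Lieb,Kast}, both less than $\log 2$.
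\end{proof}

\begin{remark}
The coding windows must be large. Holroyd, Schramm and Wilson~\cite{HSW}, who constructed a finitary 3-coloring of $\Z^2$ with a different law, showed that the coding radius of any finitary 3-coloring has infinite second moment.
\end{remark}

\section{Preliminary definitions and background}\label{sec:prelim}

\subsection{Colorings and height functions}
A vertex of $\Z^2$ is \textbf{black} if its coordinate sum is even and \textbf{white} otherwise. The black vertices form the subgroup $\Ze$. Each plaquette has a black diagonal and a white diagonal. The black vertices and diagonals form a copy of the square lattice, and the white ones form its planar dual. Two vertices are \textbf{$*$-adjacent} if they lie in a common plaquette. A \textbf{box} is a finite rectangle of vertices. We write $Q_n:=[-n,n]^2\cap\Z^2$ and $\partial Q_n:=Q_n\setminus Q_{n-1}$.

A \textbf{height function} is an integer-valued function $h$ which is even on black vertices and changes by $\pm1$ along every edge. Then $h\bmod 3$ is a proper coloring, and every proper coloring of $\Z^2$ arises in this way. We may therefore view $\sP_Q$ as a law on height functions with values in $\{0,1\}$ outside $Q$. In each plaquette, $h$ is constant on at least one diagonal, and the plaquette is two-colored exactly when $h$ is constant on both. Hence the weight of $h$ is proportional to
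\begin{equation}\label{eq:weight}
\prod_{uv}c^{-|h(u)-h(v)|/2},
\end{equation}
where the product is over the diagonals of plaquettes meeting $Q$. Since $c\ge1$, this weight is log-supermodular on the distributive lattice of height functions. So the FKG inequality and the four functions theorem~\cite{AD} apply, also when the values at some vertices are fixed.

\subsection{Finitary factors}
Translations act on configurations by $(gx)_v=x_{v-g}$. Let $\Gamma$ be a subgroup of $\Z^2$. A process is a \textbf{$\Gamma$-factor} of a process $U$ if it has the law of $\varphi(U)$, for a measurable map $\varphi$ which almost surely commutes with every $g\in\Gamma$. We omit $\Gamma$ when $\Gamma=\Z^2$. The factor is \textbf{finitary} if, for each $v$, the value $\varphi(U)_v$ is determined by $U|_{Q_R}$ for some almost surely finite stopping time $R$. For a partition, the value at $v$ is the part containing $v$. Compositions of finitary maps are finitary.

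All \iid\ processes take values in standard Borel spaces. Randomness attached to a finite set of vertices is stored at its lexicographically smallest vertex.

\subsection{Background}
The deepest result that we use about $\sP_Q$ is delocalization. For $c=1$ it is due to Chandgotia--Peled--Sheffield--Tassy~\cite{CPST} and Duminil-Copin--Harel--Laslier--Raoufi--Ray~\cite{DHLRR}. The form below follows from the logarithmic variance bound of Duminil-Copin, Karrila, Manolescu and Oulamara; see also Glazman--Lammers~\cite{GL}.

\begin{thm}[\cite{DKMO}]\label{thm:deloc}
Let $1\le c\le2$. Sample a height function on $Q_{n+1}$ with weight~\eqref{eq:weight} for $Q=Q_n$, and with prescribed values in $\{-1,0,1\}$ on $\partial Q_{n+1}$. Then the variance of $h(0)$ tends to infinity with $n$, uniformly in the prescribed values.
\end{thm}

We also use a theorem of Gandolfi, Keane and Russo~\cite{GKR}. Consider a positively associated site percolation on the square lattice which is invariant under translations and axis reflections, and is ergodic under each coordinate shift. If it has an infinite open cluster, then almost surely every finite set is surrounded by an open circuit.

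We regard a domino tiling as a perfect matching of $\Z^2$, and record at each vertex the direction of its partner. We need three facts about the uniform tiling.
\begin{enumerate}
\item[(D1)] The uniform spanning tree of $2\Z^2$ and its dual tree almost surely have one end each~\cite{Pem,BLPS}. Matching every vertex of either tree to the midpoint of the first edge on its path to infinity produces the uniform domino tiling~\cite{BP}.
\item[(D2)] The uniform tiling is stationary, and its conditional law in a box, given the outside, is uniform~\cite{BP}.
\item[(D3)] The union of two independent uniform tilings almost surely contains no infinite path~\cite{Shef,KOS}.
\end{enumerate}

Our maps are not invertible, and we do not settle the corresponding isomorphism problem.

\begin{quest}
Are the uniform 3-coloring and the uniform domino tiling finitarily isomorphic to \iid\ processes?
\end{quest}

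\section{Pairs of samples as marked processes}\label{sec:pairs}

Let $X$ be pair-regenerative, and fix an order on its alphabet. The \textbf{skeleton} of $(X,X',\cC)$ consists of the partition $\cC$, the common values of $X$ and $X'$ off the clusters, and the \emph{unordered} pair $\{X|_C,X'|_C\}$ for each $C\in\cC$. The \textbf{mark} of a cluster $C$ is the indicator that $X_v<X'_v$ at the smallest vertex $v$ of $C$. The skeleton and the marks together determine $(X,X')$, one cluster at a time.

\begin{lemma}\label{lem:marks}
Given the skeleton, the marks are independent fair bits.
\end{lemma}

\begin{proof}
For $v\in\Z^2$, let $T_v$ exchange $X$ and $X'$ on the cluster whose smallest vertex is $v$, and do nothing if there is no such cluster. Summing (R2) over the possible clusters shows that $T_v$ preserves the law of $(X,X',\cC)$. It fixes the skeleton and flips only the mark of that cluster. So the conditional law of the marks is invariant under flipping any one of them, and hence is the uniform product measure.
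\end{proof}

The pair constructed in the next proof is the coinduced process familiar from ergodic theory. The skeleton is what allows us to return from the pair to a single sample.

\begin{proof}[Proof of Theorem~\ref{thm:root}]
There is a chain of subgroups from $\Gamma$ to $\Z^2$, each of index two in the next. It therefore suffices to consider $\Gamma\subset\Gamma'\subset\Z^2$ with $[\Gamma':\Gamma]=2$, and to show that $X$ is a finitary $\Gamma'$-factor.

Let $\varphi$ be a finitary $\Gamma$-factor map from an \iid\ process $U$ to $X$. Fix $g_0\in\Gamma'\setminus\Gamma$ and set $\varphi':=g_0\varphi g_0^{-1}$. Since $X$ is stationary, $\varphi'$ is also a finitary $\Gamma$-factor map from $U$ to $X$. For every $g\in\Gamma'\setminus\Gamma$,
\begin{equation}\label{eq:twist}
\varphi g=g\varphi'\qquad\text{and}\qquad\varphi' g=g\varphi .
\end{equation}
Choose $\epsilon\colon\Z^2\to\{0,1\}$ such that, for all $v\in\Z^2$ and $g\in\Gamma'$, we have $\epsilon(v+g)=\epsilon(v)$ if and only if $g\in\Gamma$. Let $U^0$ and $U^1$ be independent copies of $U$, and define
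\[ V_v:=U^{\epsilon(v)}_v,\qquad V'_v:=U^{1-\epsilon(v)}_v,\qquad X:=\varphi(V),\qquad X':=\varphi'(V'). \]
Then $V$ and $V'$ are independent copies of $U$, so $X$ and $X'$ are independent and have the desired law.

Translating $(U^0,U^1)$ by $g\in\Gamma$ turns $(X,X')$ into $(gX,gX')$. Translating it by $g\in\Gamma'\setminus\Gamma$ turns $(V,V')$ into $(gV',gV)$, and hence, by~\eqref{eq:twist}, turns $(X,X')$ into $(gX',gX)$. Now form $\cC$ using an independent $W$. By (R1), the skeleton is unaffected by interchanging $X$ and $X'$. It is therefore a finitary $\Gamma'$-factor of the \iid\ process $(U^0,U^1,W)$.

Discard the marks, and give each cluster a new mark using a further independent fair bit at its smallest vertex. By Lemma~\ref{lem:marks}, the pair determined by the skeleton and the new marks has the law of $(X,X')$. Its first component is the required finitary $\Gamma'$-factor.
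\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:domino}]
In a one-ended tree, removing an edge leaves exactly one finite component. This component can be found in a finite window, so the direction toward infinity is a finitary function of the tree. By (D1) and Theorem~\ref{thm:Timar}, the uniform tiling is a finitary $2\Z^2$-factor of an \iid\ process.

By (D3), the vertices at which two independent tilings differ form disjoint finite loops, whose edges alternate between the two tilings. Take these loops as the clusters. Property (R1) is clear. Exchanging the tilings on a loop produces another pair of tilings with the same loops, so (R2) follows from (D2). Now apply Theorem~\ref{thm:root}.
\end{proof}

\section{Codings which commute with even translations}\label{sec:even}

From now on, $c\in[1,2]$ is fixed. The goal of this section is the following.

\begin{prop}\label{prop:even}
As $Q\uparrow\Z^2$, the laws $\sP_Q$ on colorings converge to a stationary measure $\mu_c$. It is invariant under permutations of the colors, and it is a finitary $\Ze$-factor of an \iid\ process. Moreover, if $h$ is a lift of a sample from $\mu_c$ to a height function, then
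\begin{equation}\label{eq:spread}
\sup_k\Pr\big(h(v)-h(0)=k\big)\to0\qquad\text{as }v\to\infty .
\end{equation}
\end{prop}

The tools here are largely known. The spin representation and its monotonicity come from~\cite{GM,GP,Lis,GL}. The use of monotone coupling from the past~\cite{PW} for finitary coding is due to van den Berg and Steif~\cite{BS}, and was extended to infinite-range models by Harel and Spinka~\cite{HarS}. Trees of nested clusters were used for coding in~\cite{RSgrad}. We give full details, since we need the colors and not only the spins.

Give a vertex the \textbf{spin} $+1$ if its height is $0$ or $1$ modulo $4$, and $-1$ otherwise. Let $\sigma$ and $\tau$ be the spins on the black and white vertices. For a black vertex $u$ and a neighbor $v$,
\begin{equation}\label{eq:grad}
h(v)-h(u)=\sigma(u)\tau(v).
\end{equation}
Under $\sP_Q$, the spins equal $+1$ outside $Q$. A plaquette meeting $Q$ has weight $c$, $1$ or $0$, according to whether the spins agree on two, one or none of its diagonals. With the convention $0^0=1$, this weight equals
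\[ \1_{\{\sigma\text{ agrees}\}}+\1_{\{\tau\text{ agrees}\}}\,(c-1)^{\1_{\{\sigma\text{ agrees}\}}} . \]
Expand the product of these weights. In each plaquette, declare the black diagonal open if the first term is chosen, and the white diagonal open otherwise. In plaquettes not meeting $Q$, open the white diagonal. This extends $\sP_Q$ to a law on spins and a pair of dual percolations, $\omega$ (black) and $\eta$ (white). Spins, and hence heights, are constant on their clusters. Given $(\sigma,\omega)$, the finite clusters of $\eta$ carry independent uniform spins. The number of these clusters is the cycle rank $\cyc(\omega)$.

Let $E_Q$ be the set of black diagonals of plaquettes meeting $Q$, and let $E^\pm=E^\pm_Q(\sigma)$ consist of those whose endpoints both have spin $\pm1$. For a finite set $A$ of black diagonals, define
\[ Z(A):=\sum_{\omega\subset A}(c-1)^{|A\setminus\omega|}\,2^{\cyc(\omega)}, \]
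and let $\phi_A$ be the law on $\omega\subset A$ with these weights. This is the free random-cluster measure on $A$ with $q=2$ and $p=2/(c+1)$. Define $Z^Q(A)$ and $\phi^Q_A$ in the same way, after identifying all black vertices outside $Q$. Summing over $\tau$ shows that under $\sP_Q$ the law of $\sigma$ is
\[ \nu_Q(\sigma)\propto Z(E^+)\,Z(E^-),\qquad\sigma=+1\text{ off }Q, \]
and that, given $\sigma$, the law of $\omega$ is $\phi_{E^+}\otimes\phi_{E^-}$. We also define
\[ \nu^+_Q(\sigma)\propto Z^Q(E^+)\,Z(E^-),\qquad\sigma=+1\text{ off }Q, \]
and let $\nu^-_Q$ be the image of $\nu^+_Q$ under $\sigma\mapsto-\sigma$.

\begin{lemma}\label{lem:compare}
Let $Q\subset Q'$ be boxes, let $\kappa\in\{\nu_{Q'},\nu^+_{Q'},\nu^-_{Q'}\}$, and let $v\in Q$ be black. Let $\sigma$ and $\sigma'$ be in the supports of $\nu_Q^+$ and $\kappa$, with $\sigma'\le\sigma$. Then
\[ \kappa(+1\text{ at }v\mid\sigma'\text{ off }v)\le\nu^+_Q(+1\text{ at }v\mid\sigma\text{ off }v). \]
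The same holds for $\nu^-_Q$, with both inequalities reversed.
\end{lemma}

\begin{proof}
For a diagonal $e=vu\notin A$, summing over the state of $e$ gives
\[ Z(A\cup\{e\})/Z(A)=c+\phi_A(v\leftrightarrow u), \]
and likewise for $Z^Q$. Add the diagonals at $v$ one at a time, in a fixed order. This writes the conditional odds of $+1$ at $v$ as a quotient. The numerator has one such factor for each diagonal neighbor with spin $+1$, and the denominator has one for each diagonal neighbor with spin $-1$. All factors are at least $1$.

Connection probabilities in the random-cluster model with $q=2$ increase when edges are added or vertices are identified~\cite[Chapter~3]{Grim}. We have $E^+_{Q'}(\sigma')\cap E_Q\subset E^+_Q(\sigma)$, and the diagonals in $E_{Q'}\setminus E_Q$ have both ends outside $Q$. So every factor in the numerator for $\kappa$ is at most the corresponding factor for $\nu_Q^+$. Since $E^-_Q(\sigma)\subset E^-_{Q'}(\sigma')$, every factor in the denominator for $\nu^+_Q$ is at most the corresponding factor for $\kappa$. The argument for $\nu_Q^-$ is symmetric.
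\end{proof}

\begin{lemma}\label{lem:mag}
The mean of $\sigma(0)$ under $\nu^+_{Q_n}$ tends to $0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Consider height functions on $Q_{n+1}$ which vanish on the black vertices of $\partial Q_{n+1}$, with weight~\eqref{eq:weight} for $Q=Q_n$. Repeat the expansion above, now opening the black diagonal in plaquettes not meeting $Q_n$. This shows that the black spins have law $\nu^+_{Q_n}$. The white heights on $\partial Q_{n+1}$ are $\pm1$. Conditioning on them and applying Theorem~\ref{thm:deloc}, we find that the variance of $h(0)$ tends to infinity.

Let $p_k:=\Pr(h(0)=k)$ for even $k$. Apply the four functions theorem to the height functions with black boundary value $-2$ and $h(0)=k$, and those with black boundary value $0$ and $h(0)=k-2$. After shifting heights by $2$, it gives $p_{k+2}\,p_{k-2}\le p_k^2$. The support of $(p_k)$ is an interval of even integers, so $(p_k)$ is log-concave. A log-concave law whose largest atom is $m$ has variance $O(m^{-2})$, and hence $\max_kp_k\to0$. By unimodality, the alternating sum $\sum_k(-1)^{k/2}p_k$, which is the mean of $\sigma(0)$, is at most $2\max_kp_k$ in absolute value.
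\end{proof}

\begin{lemma}\label{lem:black}
As $Q\uparrow\Z^2$, the law of $(\sigma,\omega)$ under $\sP_Q$ converges. The limit is invariant under $\sigma\mapsto-\sigma$ and is a finitary $\Ze$-factor of an \iid\ process. Under the limit, all clusters of $\omega$ and of its dual $\eta$ are finite.
\end{lemma}

\begin{proof}
Give each black vertex an independent unit-rate Poisson clock on $(-\infty,0]$, with independent uniform labels on its rings. These drive the heat-bath dynamics of all our measures: at a ring, the spin is set to $+1$ if and only if the label is at most its conditional probability of being $+1$. Let $\sigma^{\pm,Q,t}$ be the state at time $0$ of the dynamics for $\nu^\pm_Q$, started at time $-t$ from the constant configuration $\pm1$. It depends only on the clocks in $Q$.

Let $Q\subset Q'$ and $t\le t'$. By Lemma~\ref{lem:compare}, the dynamics for any of $\nu_{Q'}$ and $\nu^\pm_{Q'}$, started at time $-t'$ from any state in its support, ends between $\sigma^{-,Q,t}$ and $\sigma^{+,Q,t}$. In particular, if these two configurations agree at $v$, then they still agree there, with the same value, when $Q$ and $t$ are increased. As $t\to\infty$, the law of $\sigma^{\pm,Q,t}$ tends to $\nu_Q^\pm$. By Lemma~\ref{lem:mag}, they therefore almost surely agree at $v$ for some $Q$ and $t$. Let $\sigma(v)$ be this common value. Then $\sigma$ is a finitary $\Ze$-factor of the clocks. Starting the dynamics in equilibrium shows that $\nu_Q$ and $\nu^\pm_Q$ all converge to its law $\nu$.

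It follows that $\nu$ is invariant under $\sigma\mapsto-\sigma$ and under the translations and axis reflections of the black lattice. It is mixing, as a factor of an \iid\ process. It is positively associated, since each $\nu_Q^+$ is by Lemma~\ref{lem:compare} with $Q'=Q$. By the theorem of Gandolfi, Keane and Russo, infinite clusters of $+1$ and of $-1$ in the black lattice cannot coexist. By symmetry, neither exists.

Given $\sigma\sim\nu$, sample $\omega$ independently on each of these finite clusters, according to $\phi_A$, where $A$ is the set of diagonals in the cluster. This is a finitary operation. The same rule gives the conditional law of $\omega$ under $\sP_Q$, so $(\sigma,\omega)$ converges in law. Clearly $\omega$ has only finite clusters.

The law of the spins under $\sP_Q$ is defined symmetrically in black and white. So $\tau$ converges in law to a translate of $\nu$, whose spin clusters are finite. Under $\sP_Q$, each cluster of $\eta$ lies in a spin cluster of $\tau$. Hence the clusters of $\eta$ are also finite in the limit.
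\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:even}]
By planar duality, each finite cluster of $\omega$ or $\eta$ is surrounded by a unique adjacent cluster of the other percolation, its \textbf{parent}. This makes the clusters into a tree. Let $C$ be a finite white cluster with parent $A$. By~\eqref{eq:grad}, under $\sP_Q$ and given $(\sigma,\omega)$, the increments $\xi_C:=h(C)-h(A)$ are independent uniform signs. Also by~\eqref{eq:grad}, every child $A'$ of $C$ satisfies
\begin{equation}\label{eq:tree}
h(A')=h(A)+\big(1-\sigma(A)\sigma(A')\big)\,\xi_C .
\end{equation}
In terms of colors, $C$ receives a uniform color different from that of $A$. The child $A'$ receives the color of $A$ if $\sigma(A')=\sigma(A)$, and the third color otherwise.

Realize this rule by attaching to each $C$ an independent uniform ordering $(\rho_1,\rho_2,\rho_3)$ of the colors, and giving $C$ the first color in it which differs from that of $A$. When $\sigma(A')\ne\sigma(A)$, the color of $A'$ is then $\rho_3$, unless $A$ has color $\rho_3$, in which case it is $\rho_2$. Consider two successive sign changes of $\sigma$ along a line of descent, governed by orderings $\rho$ and then $\rho'$. If $\rho'_3=\rho_1$, the color after the second change is $\rho_1$, whatever the color before the first. This has probability $1/3$.

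Now let $(\sigma,\omega)$ have the limiting law. Every cluster has infinitely many ancestors, and any two ancestral lines merge. The events that $\sigma$ is eventually $+1$, or eventually $-1$, along these lines are $\Ze$-invariant, disjoint and equally likely. By ergodicity, both are null. So every ancestral line has infinitely many sign changes. Splitting them into disjoint successive pairs, we see that the color of each vertex is almost surely determined by finitely many ancestors and their orderings. This defines a coloring which is a finitary $\Ze$-factor of an \iid\ process. Let $\mu_c$ be its law.

With probability close to one, the colors in a given finite set are determined in this way inside a fixed large box. The same determination is valid under $\sP_Q$, so Lemma~\ref{lem:black} gives $\sP_Q\to\mu_c$. Permuting the colors in all the orderings permutes the colors of the output, so $\mu_c$ is invariant under color permutations. If $h\sim\sP_Q$ and $g$ is white, then $1-gh\sim\sP_{Q+g}$. Thus translation by $g$ acts on $\mu_c$ as a color permutation, and $\mu_c$ is stationary.

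Finally, fix $m$, and consider the white ancestors of the origin responsible for the first $m$ sign changes on its ancestral line. Given $(\sigma,\omega)$, once $v$ is far enough away, none of them is an ancestor of the cluster of $v$ or contains $v$. By~\eqref{eq:tree}, $h(v)-h(0)$ is then a sum of $m$ independent uniform terms $\pm2$ and a remainder independent of them. Since $m$ is arbitrary, \eqref{eq:spread} follows.
\end{proof}

As a limit of the measures $\sP_Q$, the measure $\mu_c$ has the \textbf{Gibbs property}: given the colors outside a finite set, each proper completion has probability proportional to $c^N$, where $N$ counts the two-colored plaquettes meeting that set.

\section{Disagreement clusters of two samples}\label{sec:disagree}

In this section we prove the following.

\begin{prop}\label{prop:pair}
The measure $\mu_c$ is pair-regenerative.
\end{prop}

Exchanging two samples on a cluster of disagreement goes back to van den Berg~\cite{vdB}. Our proof that the clusters are finite follows the outline of Sheffield's cluster-swapping arguments~\cite{Shef}, which combine the counting of Burton and Keane~\cite{BK} with a non-coexistence argument of Zhang's type (see~\cite[Chapter~6]{Grim}).

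Let $\chi$ and $\chi'$ be independent samples from $\mu_c$. Let $h$ and $h'$ be the height functions with $h(0)=h'(0)=0$ such that $\chi\equiv\chi(0)+h$ and $\chi'\equiv\chi'(0)+h'$ modulo $3$. Set
\[ D:=(h-h')/2 . \]
This function is integer-valued and changes by at most $1$ along each edge. Translating $(\chi,\chi')$ translates $D$ and adds a constant to it. In the next two lemmas, paths and components refer to $*$-adjacency.

\begin{lemma}\label{lem:ends}
Almost surely, there is no $k\in\Z$ for which a component of $\{D\ge k\}$ can be split into three or more infinite components by removing a finite set.
\end{lemma}

\begin{proof}
A \textbf{$k$-junction} is a finite connected set $F\subset\{D\ge k\}$ which is adjacent to at least three infinite components of $\{D\ge k\}\setminus F$. A component as in the lemma contains a $k$-junction, since the removed set can be enlarged to a finite connected subset of that component. Suppose that junctions exist with positive probability. Then, for some $M$, the box $Q_M$ contains a junction of some level with positive probability. By stationarity, the expected maximal number of disjoint junctions in $Q_{N-1}$ is at least $\delta N^2$, for some $\delta>0$ and all large $N$.

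Fix a disjoint family of junctions in $Q_{N-1}$. Let $n_k$ be the number of maximal proper arcs of the cycle $\partial Q_N$ on which $D\ge k$. Each such arc begins with a step from $k-1$ to $k$, so $\sum_kn_k\le8N$. If $D\ge k$ on the whole cycle, then there is no $k$-junction in $Q_{N-1}$. Otherwise, in the graph $\{D\ge k\}\cap Q_N$, contract each of the $n_k$ arcs to a terminal, and contract each $k$-junction of the family to a vertex. Removing one of the latter vertices splits its component into parts, at least three of which contain terminals. So this vertex has degree at least three in a minimal tree joining the terminals of its component. The leaves of such a tree are terminals, and hence the family contains at most $n_k$ junctions of level $k$. The whole family has at most $8N$ members, a contradiction for large $N$.
\end{proof}

\begin{lemma}\label{lem:noperc}
Almost surely, for every $k\in\Z$, all components of $\{D\ge k\}$ are finite.
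\end{lemma}

\begin{proof}
Let $K\in\Z\cup\{\pm\infty\}$ be the supremum of those $k$ for which $\{D\ge k\}$ has an infinite component. The pair $(\chi,\chi')$ is ergodic by Proposition~\ref{prop:even}. So one of the invariant events $\{K\in\Z\}$, $\{K=\infty\}$ and $\{K=-\infty\}$ has probability one. In the first case, $Y_v:=K-D(v)$ is a stationary field, and the variables $D(v)=Y_0-Y_v$ are tight. This contradicts~\eqref{eq:spread}. It remains to rule out $K=\infty$. In that case $\{D\ge1\}$ has an infinite component, and by interchanging $\chi$ and $\chi'$, so does $\{D\le-1\}$.

Divide $\partial Q_r$ into its eight closed half-sides $I_1,\dots,I_8$, in cyclic order. For $R>r$, let $A_i^R$ be the event that a path in $\{D\ge1\}\setminus Q_{r-1}$ joins $I_i$ to $\partial Q_R$. We claim that
\begin{equation}\label{eq:sqrt}
\Pr\big((A_i^R)^c\big)^8\le\Pr\Big(\bigcap_{j=1}^8(A_j^R)^c\Big).
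\end{equation}
To see this, take two independent height functions with law $\sP_{Q_n}$, and define $D$ after subtracting their values at the origin. Condition on these two values. The events $A_j^R$ are then increasing in the first function and decreasing in the second. They are equally likely, by the symmetries of the square. So the FKG inequality gives~\eqref{eq:sqrt} for the conditional measure. Jensen's inequality removes the conditioning, and letting $n\to\infty$ proves the claim.

The right side of~\eqref{eq:sqrt} is at most the probability that no infinite component of $\{D\ge1\}$ meets $Q_r$, which tends to $0$ as $r\to\infty$. Let $R\to\infty$, and argue in the same way for $\{D\le-1\}$. For large $r$, we obtain with positive probability eight infinite paths avoiding $Q_{r-1}$, the $i$-th starting in $I_i$, which lie in $\{D\ge1\}$ for odd $i$ and in $\{D\le-1\}$ for even $i$. Paths of the two kinds cannot cross, even diagonally, because $D$ changes by at most $1$ along an edge. By planarity, on this event, $\{D\ge1\}\setminus Q_{r-1}$ has at least four infinite components meeting $\partial Q_r$.

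We now join these components by a finite modification. Let
\[ \tilde h(v):=\max\{h(v),\,4r+2-|v|_1\}. \]
This is a height function with $\tilde h\ge h$. Since $h'(v)\le|v|_1$, it satisfies $\tilde h\ge h'+2$ on $Q_r$. We check that it differs from $h$ at only finitely many vertices. The function $h(v)+|v|_1$ does not decrease along steps which increase $|v|_1$. Along each of the four half-axes, $h$ increases infinitely often, by color symmetry and mixing under even translations. Hence $h(v)+|v|_1\to\infty$ as $v\to\infty$, as required.

The set $\{(\tilde h-h')/2\ge1\}$ thus contains $Q_r$ and $\{D\ge1\}$, and agrees with $\{D\ge1\}$ outside a finite set. So it has a component which is split into at least four infinite components by removing a finite set. The coloring $\chi(0)+\tilde h\bmod3$ is a finite modification of $\chi$. By the Gibbs property, its joint law with $\chi'$ is absolutely continuous with respect to $\mu_c\otimes\mu_c$. This contradicts Lemma~\ref{lem:ends}.
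\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pair}]
Let $\Delta:=\{v:\chi(v)\ne\chi'(v)\}$. Call a plaquette \textbf{split} if it meets $\Delta$ in exactly the two ends $u,v$ of a diagonal. In a split plaquette, the other two vertices have the same color, since otherwise they would force the colors at $u$ and $v$. There are therefore two possibilities. Either the plaquette is \textbf{parallel}, meaning that $\chi(u)=\chi(v)$ and $\chi'(u)=\chi'(v)$, and its two weights have product $c^2$. Or it has three colors in both colorings, and the product is $1$.

Using an independent \iid\ process $W$, place a \textbf{bond} between $u$ and $v$ in each parallel plaquette with probability $1-c^{-2}$. Let $\cC$ be the partition of $\Delta$ into components with respect to lattice edges and bonds. This definition is symmetric in $\chi$ and $\chi'$, so (R1) holds.

The complement of $\Delta$ is the set on which $D$ lies in one particular residue class modulo $3$. Along an edge, $D$ changes by at most $1$, and along a bond it does not change. So on each cluster, $D$ stays strictly between two successive members of that class. By Lemma~\ref{lem:noperc}, all clusters are finite. It follows that $\cC$ is a finitary factor of $(\chi,\chi',W)$.

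It remains to check (R2). Exchange $\chi$ and $\chi'$ on a cluster $C$, keeping the bonds. Both colorings remain proper, since they agree at every neighbor of $C$ outside $C$. The set $\Delta$, the set of split plaquettes and the partition $\cC$ are unchanged. By the Gibbs property, it suffices to show that the joint weight of the two colorings and the bonds is unchanged in each plaquette.

In a plaquette which is not split, the vertices of $\Delta$ are connected by lattice edges. The same is true, through the bond, in a plaquette which has a bond. In both cases, the two colorings of the plaquette are either left alone or exchanged entirely, and the joint weight is unchanged. A split plaquette without a bond has joint weight $c^2\cdot c^{-2}=1$ if it is parallel, and $1$ if it is not. So its weight is unchanged as well.
\end{proof}

\begin{remark}
It is important here to work with the colors, and not only with the arrows. Without them, $D$ is defined only up to a constant. The colors select a residue class of levels at which to cut, and they do so in a way which is symmetric in the two samples.
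\end{remark}

\section{Proof of Theorem~\ref{thm:six}}\label{sec:proof}

\begin{proof}[Proof of Theorems~\ref{thm:six} and~\ref{thm:colorings}]
Let $1\le c\le2$. By Proposition~\ref{prop:even}, the measures $\sP_Q$ converge to a stationary measure $\mu_c$, which is a finitary $\Ze$-factor of an \iid\ process. By Proposition~\ref{prop:pair}, $\mu_c$ is pair-regenerative. Since $\Ze$ has index two in $\Z^2$, Theorem~\ref{thm:root} shows that $\mu_c$ is a finitary factor of an \iid\ process. The case $c=1$ is Theorem~\ref{thm:colorings}.
\end{proof}

\end{document}
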